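\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
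\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Solitary wave of the pressureless Euler-Poisson system]{From spectral to nonlinear stability for solitary waves of arbitrary amplitude of the pressureless Euler-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ion-acoustic solitary waves in a cold plasma on the line, with electrons obeying the Boltzmann relation. Perturbations are small only in energy, so the ion density may develop delta shocks and vacuum. We construct global entropy solutions for all data of finite energy. We then prove that a solitary wave of arbitrary amplitude is orbitally and asymptotically stable among all entropy solutions, provided that its linearization has no unstable or neutral modes besides those given by translation and change of speed. Haragus and Scheel verified this condition for speeds near the sound speed, so for those waves the stability is unconditional. Neither smoothness nor closeness to the wave is assumed at positive times. The proof localizes the relative energy estimate that Duan and Liu used for rarefaction waves. Oleinik's entropy condition and the supersonic speed of the wave take over the role of dissipation.
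\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Problem}
In ion dynamics with viscosity or collisions, the nonlinear stability of wave patterns can be proved by energy methods; see \cite{DL1,DL2} for rarefaction waves. Much less is known about the waves of an inviscid plasma. The most familiar of them is the ion-acoustic solitary wave of Sagdeev \cite{Sa}, and its nonlinear stability on the line is our subject.

Cold ions with slab symmetry obey the pressureless Euler-Poisson system
\begin{equation}\label{EP}
\left\{\begin{aligned}
&\pa_t\rho+\pa_x(\rho u)=0,\\
&\pa_t(\rho u)+\pa_x(\rho u^2)=-\rho\,\pa_x\phi,\\
&-\pa_x^2\phi=\rho-e^{\phi}.
\end{aligned}\right.
\end{equation}
The unknowns are the ion density $\rho\ge0$, the ion velocity $u$ and the electric potential $\phi$. The electron density is $n=e^\phi$. We prescribe data $[\rho,u](0)=[\rho_0,u_0]$ and the far field $[\rho,u,\phi]=[1,0,0]$. The sound speed of this state is $1$.

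Two features of \eqref{EP} obstruct the usual theory of solitary waves. First, the energy-momentum functional is indefinite at high frequencies, so there is no evident Lyapunov function. Second, smooth solutions break down. Along a particle path $v=1/\rho$ satisfies $\ddot v=1-nv\le1$, so the density blows up if $u_0'\le-\sqrt{2\rho_0}$ at one point, cf.~\cite{Liu,BCK}. A perturbation of arbitrarily small energy can arrange this. A stability theorem in the energy space must therefore deal with densities that are measures.

\subsection{Balance laws and entropy solutions}
A \emph{state} is a pair $[\rho,u]$, where $\rho\ge0$ is a Radon measure with $\rho-1\in H^{-1}(\R)$ and $u\in L^2(\rho)$. It determines a unique potential $\phi\in H^1$. We write $j=\rho u$ and define the energy by
$$
\CE=\int_\R\mathfrak e,\qquad \mathfrak e=\tfrac12\rho u^2+\tfrac12\phi_x^2+n\phi-n+1 .
$$
By Lemma \ref{poisson} there is a continuous nondecreasing function $\Lambda$, fixed from now on, such that $\|\phi\|_{H^1}+\|\phi_x\|_{L^\infty}\le\Lambda(\CE)$. If the continuity equation holds and the energy is bounded, then by Lemma \ref{current} the electron current $\CJ=j-\phi_{xt}$ belongs to $L^\infty_tH^1_x$ and satisfies
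\begin{equation}\label{J}
n_t+\CJ_x=0,\qquad \CJ-(\CJ_x/n)_x=j.
\end{equation}

An \emph{entropy solution} is a family of states $[\rho,u](t)$, $t\ge0$, with the following properties. The map $t\mapsto[\rho,j](t)$ is continuous in the sense of distributions, and $\CE(t)\le\CE(0)$ for all $t$. For a.e.\ $t>0$, for $\rho(t)\otimes\rho(t)$-a.e.\ $x_1<x_2$ and for all $0<\tau\le t$, Oleinik's condition holds:
\begin{equation}\label{ole}
u(t,x_2)-u(t,x_1)\le\frac{x_2-x_1}{\tau}+\Lambda(\CE(0))\,\tau .
\end{equation}
Finally, in the sense of distributions on $(0,\infty)\times\R$,
\begin{equation}\label{laws}
\rho_t+j_x=0,\qquad j_t+\big(\rho u^2+n-\tfrac12\phi_x^2\big)_x=0,\qquad
\mathfrak e_t+\big(\tfrac12\rho u^3+\phi\CJ\big)_x\le0 .
\end{equation}

Every interval of length $l$ has mass at least $l\inf n-2\|\phi_x\|_{L^\infty}$. Hence every interval of a fixed large length contains a set of positive mass on which $|u|\le C$. Then \eqref{ole} gives $|u|\le C(1+1/t)$, so the flux $\rho u^3$ is well defined.

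For a classical solution, \eqref{ole} follows from the fact that the backward characteristics through $x_1$ and $x_2$ have not met by time $t-\tau$. Classical solutions of finite energy are therefore entropy solutions for as long as they exist.

\subsection{Solitary waves and the linearized system}
Let $c_*\approx1.585$ be the positive root of $e^{c^2/2}=1+c^2$. For each $c\in(1,c_*)$ there is a smooth even solitary wave $[R,U,\Phi](x-ct)$. With $N=e^\Phi$ it is given by
\begin{equation}\label{prof}
R=\frac{c}{c-U},\qquad \Phi=cU-\tfrac12U^2,\qquad \tfrac12(\Phi')^2=N-1-cU,\qquad 0<U<c .
\end{equation}
Its maximal density tends to $1$ as $c\to1$ and to $\infty$ as $c\to c_*$.

We use the variables $Y=[r,m]$, the perturbation of the density and $R$ times the perturbation of the velocity. In the frame $z=x-ct$ the linearized system is $Y_t=\CA_cY$, where
\begin{equation}\label{Ac}
\CA_cY=\Big[\big((c-U)r-m\big)',\ \big((c-U)m\big)'-U'm-R\,(G_Nr)'\Big]
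\end{equation}
and $G_N=(N-\pa_z^2)^{-1}$. Differentiating the profile equations in $z$ and $c$ gives $\CA_cY_1=0$ and $\CA_cY_2=-Y_1$, where
$$
Y_1=[R',RU'],\qquad Y_2=[\pa_cR,R\,\pa_cU].
$$
Let $H^s_\al=\{g:e^{\al z}g\in H^s\}$ and $\CX^s_\al=H^{s-1}_\al\times H^s_\al$. The spectral condition reads as follows.

\begin{description}
\item[$(\CS)$] For some $\al\in(0,\sqrt{1-c^{-2}})$, the operator $\CA_c$ on $\CX^0_\al$ has no nonzero eigenvalue with $\operatorname{Re}\la\ge0$, and its generalized kernel is spanned by $Y_1$ and $Y_2$.
\end{description}

This is a statement about a system of four ordinary differential equations. Generalized eigenfunctions belong to every $\CX^s_\al$, and we show in the Appendix that the value of $\al$ does not matter. Haragus and Scheel \cite{HS} proved that \emph{there is $c_1>1$ such that $(\CS)$ holds for $1<c<c_1$}. In fact they obtained exponential decay of the weighted linearized flow modulo $Y_1$ and $Y_2$; see also the accounts in \cite{BK,RS}.

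\subsection{The main result}
Given a state and parameters $(c,X)$, we evaluate the profile at $z=x-X$ and put $w=u-U$, $\psi=\phi-\Phi$. The relative energy is
\begin{equation}\label{h}
H=\int_\R h,\qquad h=\tfrac12\rho w^2+\tfrac12\psi_x^2+N\big(\psi e^\psi-e^\psi+1\big).
\end{equation}
When it is small, $H$ is comparable to $\|\rho-R\|_{H^{-1}}^2+\int\rho w^2$.

\begin{theorem}\label{main}
Let $c_0\in(1,c_*)$ satisfy $(\CS)$, let $1<\si<c_0$, and put $\ka=\frac12\sqrt{1-c_0^{-2}}$. There are $\de_0,C_0>0$ with the following property. Let $[\rho_0,u_0]$ be a state whose relative energy with respect to $(c_0,0)$ equals $\de^2$, where $0\le\de\le\de_0$. Then a global entropy solution with these data exists. For every such solution there are Lipschitz functions $c(t)$, $X(t)$ such that the relative energy with respect to $(c(t),X(t))$ satisfies
\begin{equation}\label{orb}
\sup_{t\ge0}\big\{H(t)+|c(t)-c_0|^2\big\}+\|\dot X-c_0\|_{L^\infty}^2
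+\int_0^\infty\!\!\int_\R e^{-\ka|x-X(t)|}h\,dt\le C_0\de^2,
\end{equation}
and $\|w(t)\|_{L^\infty(\rho(t))}\le C_0\de^{1/3}$ for a.e.\ $t\ge1$. Moreover, there is a number $c_+$ such that
\begin{equation}\label{asy}
\lim_{t\to\infty}c(t)=\lim_{t\to\infty}\frac{X(t)}t=c_+,\qquad
\lim_{t\to\infty}\int_{x>\si t}h(t)=0 .
\end{equation}
\end{theorem}

\begin{corollary}
For every $c_0\in(1,c_1)$, the solitary wave is orbitally and asymptotically stable in the energy space, in the sense of \eqref{orb} and \eqref{asy}, with no further hypothesis.
\end{corollary}

The proof of \eqref{orb} works on any time interval on which the solution is defined. In particular, a classical solution stays close to the wave up to its breakdown.

The limits of the result are these. We do not verify $(\CS)$ outside the range covered by \cite{HS}. For larger speeds the theorem reduces nonlinear stability to the eigenvalue problem and goes no further; \cite{HS} reports numerical evidence of instability at finite amplitude. We do not treat warm ions. We also make no claim of uniqueness, and none is needed, since the estimates hold for every entropy solution.

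\subsection{Literature}
The linear theory on the line is due to Haragus-Scheel \cite{HS} for cold ions and to Bae-Kwon \cite{BK} for isothermal ions. Both works concern small waves and use the weighted spaces of Pego-Weinstein \cite{PW}. Rousset-Sun \cite{RS} proved the nonlinear stability of small line solitary waves in three dimensions, for a positive pressure. There transverse dispersion keeps the solution smooth, as it does near the constant state for cold ions \cite{EJW}. The paper \cite{RS} records nonlinear stability in one dimension as an open problem.

The closest result on the line is due to Bae-Cuccagna-Maeda \cite{BCM}. They prove that a solution converges to a solitary wave \emph{if} it stays close to the wave for all time. Theorem \ref{main} proves the closeness instead of assuming it, continues past the formation of delta shocks \cite{BKK}, and uses no smallness of the wave.

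Our starting point is the work of Duan-Liu \cite{DL1,DL2} on rarefaction waves. In the relative entropy estimate, they rewrite the coupling between the ions and the field by means of the continuity and Poisson equations, see \cite[Lemma 3.2]{DL2}. The coupling becomes the time derivative of a field energy, plus quadratic terms that carry a derivative of the background wave. We use this computation in an exact and local form. The relative entropy method itself goes back to Dafermos \cite{Da} and DiPerna \cite{Di}. Han-Kwan \cite{HK} used it with Boltzmann electrons, and Kang-Vasseur \cite{KV} combined it with weights and shifts.

We borrow several other ideas. Monotone weights that travel with a soliton come from Martel-Merle \cite{MM}. Mizumachi \cite{Mi} proved stability in the energy space without a Lyapunov function, for lattice solitons. A weighted energy estimate is paired with a lower order linear estimate in \cite{MZ,KMM,RS,BCM}. Sticky particles and Oleinik's condition are standard for pressureless gases \cite{ERS,BG,HW,NT,BGSW}, and Section \ref{sec.ex} adapts them to Boltzmann electrons and infinite mass.

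\subsection{Key points of the proof}
\begin{itemize}
\item For a rarefaction wave, the terms that carry $U'$ are handled by monotonicity and viscosity. Here $U'$ changes sign and is not small. We multiply the local relative energy inequality by an increasing weight. Since the wave is supersonic, the flux then acts as a dissipation. Making the weight steep across the wave absorbs all top order terms, whatever the amplitude.
\item The kinetic energy flux is cubic, so it cannot be bounded by the energy. Condition \eqref{ole} repairs this. A fast ion would have to push the ions in front of it, and small energy therefore forces a small velocity in $L^\infty$.
\item The remaining terms are local and of lower order. We estimate them with the linearized semigroup in a Sobolev space of negative order, where measures are admissible source terms.
\item The relative energy is controlled by the change of speed, and the change of speed by the time integral of the local energy. This integral must be bounded by the \emph{initial} energy, since a bound by $\sup_tH$ would not close the argument. We use two exponential weights of different rates, which meet at a distance $L$ ahead of the wave. The feedback between the two estimates is then exponentially small in $L$.
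\end{itemize}

Section \ref{sec.wave} collects the properties of the wave and of its linearization. The a priori estimates occupy Section \ref{sec.ap}. Entropy solutions are constructed in Section \ref{sec.ex}, and Theorem \ref{main} is proved in Section \ref{sec.gl}. The Appendix contains the elliptic lemmas and the proof of the linear decay estimate.

\medskip
\noindent{\it Notations.} Integrals without limits are taken over $\R$, and $\langle\cdot,\cdot\rangle$ is the pairing of distributions with test functions. We fix $\si'\in(1,\si)$ and set
\begin{equation}\label{par}
p(z)=e^{-\ka|z|},\qquad 0<\be\le\ka/3\ \text{ with }\ \si'(1-\be)>1,\qquad \al=\be/4 .
\end{equation}
We write $\CX^s=\CX^s_\al$. The operator $G=(1-\pa_z^2)^{-1}$ is convolution with $\frac12e^{-|z|}$. Constants $C$ may depend on $c_0$ and on \eqref{par}, but never on $\de$, on time, or on the parameters $L$ and $\de_1$ of Section \ref{sec.ap}.

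\section{Solitary waves of the Euler-Poisson system}\label{sec.wave}

\begin{lemma}\label{wave}
The profile depends smoothly on $c$. For $c$ near $c_0$ and all $k,l\ge0$,
$$
\big|\pa_z^k\pa_c^l[R-1,U,\Phi]\big|\le C_{k,l}\,p .
$$
Moreover $R,N\ge1$, and
\begin{equation}\label{id}
RU=c(R-1),\qquad (c-U)U'=\Phi',\qquad \Phi''=N-R .
\end{equation}
\end{lemma}

\begin{proof}
Let $g(U)=e^{cU-U^2/2}-1-cU$. Then $g(0)=g'(0)=0$, and $g''$ has the sign of $(c-U)^2-1$. Also $g(c)<0$ because $c<c_*$. So $g$ has exactly one zero in $(0,c)$, this zero is simple, and \eqref{prof} defines a homoclinic orbit. It decays at the rate $\sqrt{1-c^{-2}}$, which exceeds $\ka$. The linearization of $\Phi''=N-R$ is a Schr\"odinger operator whose kernel is spanned by the odd function $\Phi'$. The implicit function theorem, in the space of even functions of size $O(p)$, gives the dependence on $c$. The identities follow from \eqref{prof}.
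\end{proof}

Define two linear functionals, depending on $c$, by
$$
\ell_1(Y)=\langle m+cr,U\rangle,\qquad \ell_2(Y)=\langle m+cr,U'\rangle .
$$

\begin{lemma}\label{alg}
One has $\ell_1\circ\CA_c=0$, $\ell_1(Y_1)=\ell_2(Y_2)=0$ and $\ell_2(Y_1)>0$.
\end{lemma}

\begin{proof}
Integrate by parts and use \eqref{id}. The terms containing $m$ cancel, and
$$
\ell_1(\CA_cY)=c\langle G_Nr,R'\rangle-c\langle r,\Phi'\rangle .
$$
This vanishes because $(N-\pa_z^2)\Phi'=R'$. The next two identities hold by parity. Finally $cR'=R^2U'$, so $\ell_2(Y_1)=\int(R+R^2)(U')^2$.
\end{proof}

The hypothesis $(\CS)$ is used only through the next statement, which is proved in the Appendix.

\begin{proposition}\label{lin}
Assume $(\CS)$ for $c=c_0$. Then $\CA=\CA_{c_0}$ generates a group on $\CX^{-2}$, with domain $\CX^{-1}$. There are $b>0$ and a bounded projection $\Pi$ on $\CX^{-2}$, commuting with the group and with kernel $\operatorname{span}\{Y_1,Y_2\}$, such that
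$$
\|e^{t\CA}\Pi Y\|_{\CX^{-2}}\le Ce^{-bt}\|Y\|_{\CX^{-2}},\qquad t\ge0 .
$$
Furthermore $\ell_1(Y_2)\ne0$.
\end{proposition}

\section{The a priori estimates}\label{sec.ap}

Let $[\rho,u]$ be an entropy solution, and let $c(t)$, $X(t)$ be Lipschitz on $[0,T]$. With the profile evaluated at $z=x-X(t)$, put
$$
r=\rho-R,\qquad m=\rho w,\qquad Y=[r,m],\qquad \Ga=e^\psi-1-\psi,
$$
$$
a=\dot X-c,\qquad \CM=\dot c\,\pa_c-a\,\pa_z .
$$
The time derivative of a profile $g$ at fixed $x$ is $-cg'+\CM g$. Our a priori assumption is
\begin{equation}\label{aps}
\ell_1(Y)=\ell_2(Y)=0\ \text{ and }\ |c-c_0|\le\de_1\ \text{ on }[0,T],\qquad H(0)\le\de_1,
\end{equation}
where $\de_1$ is small. We write $\eps=\de_1^{1/6}$.

The difference between the relative and the absolute energy is affine in $[\rho,j,\phi_x,n]$:
\begin{equation}\label{aff}
h=\mathfrak e-Uj+\tfrac12U^2\rho-\Phi'\phi_x-\Phi n+\tfrac12(\Phi')^2+N-1 .
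\end{equation}
We integrate, using $\int(\Phi'\phi_x+\Phi n)=\langle\rho,\Phi\rangle$ and $\frac12U^2+\Phi=cU$. This gives $\CE=\CE_c+\ell_1(Y)+H$, where $\CE_c$ is the energy of the solitary wave. Since $\ell_1(Y)=0$ and $\CE(t)\le\CE(0)$,
\begin{equation}\label{Hc}
H(t)\le H(0)+C|c(t)-c(0)|\le C\de_1 .
\end{equation}
The relative Poisson equation is
\begin{equation}\label{rP}
r=n-N-\psi_{xx}=(N-\pa_x^2)\psi+N\Ga .
\end{equation}
It follows that $\|\psi\|_{H^1}+\|r\|_{H^{-1}}\le CH^{1/2}$ and that $h$ is comparable to $\rho w^2+\psi_x^2+\psi^2$.

Let $F=(n-\frac12\phi_x^2)_x$, which is $\rho\phi_x$ for smooth solutions. Expanding $\phi=\Phi+\psi$ gives
\begin{equation}\label{F}
F=\rho\Phi'+(R+n-N)\psi_x-\tfrac12(\psi_x^2)_x .
\end{equation}
The first two laws in \eqref{laws} become
\begin{gather*}
r_t+(m+Ur)_x=-\CM R,\\
m_t+(Um+\rho w^2)_x+U'm=-(F-\rho\Phi')-\rho\,\CM U .
\end{gather*}
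By \eqref{rP}, $\psi=G_Nr-G_N(N\Ga)$. In the variables $(t,z)$ we therefore have
\begin{equation}\label{Yeq}
\pa_tY=\CA_cY+aY_1-\dot c\,Y_2+\CR,\qquad \CR=a\,\pa_zY+[0,\,-r\CM U+\CR_2],
\end{equation}
with the quadratic term
$$
\CR_2=\big(\tfrac12\psi_z^2-\rho w^2\big)_z-(n-N)\psi_z+R\,\big(G_N(N\Ga)\big)_z .
$$

\begin{lemma}\label{mod}
Let $\CD_0=\int p\,h$. For a.e.\ $t\in[0,T]$, $|a|\le C\CD_0^{1/2}$ and $|\dot c|\le C\CD_0$.
\end{lemma}

\begin{proof}
If a function and its derivative are $O(p)$, its pairings with $r$ and $m$ are $O(\CD_0^{1/2})$. This follows from \eqref{rP} and the Cauchy-Schwarz inequality. Since $N\ge1$ and $\ka<1$, the operator $G_N$ preserves this class of functions. Hence
$$
|\ell_2(\CA_cY)|+|(\pa_c\ell_i)(Y)|\le C\CD_0^{1/2},\qquad
|\ell_i(\CR)|\le C(|a|+|\dot c|)\CD_0^{1/2}+C\CD_0 .
$$
Differentiate $\ell_i(Y)=0$ in time, and use \eqref{Yeq} and Lemma \ref{alg}:
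\begin{align*}
|\dot c|\,|\ell_1(Y_2)|&\le C\CD_0+C(|a|+|\dot c|)\CD_0^{1/2},\\
|a|\,\ell_2(Y_1)&\le C\CD_0^{1/2}+C(|a|+|\dot c|)\CD_0^{1/2}.
\end{align*}
The coefficients on the left are bounded below by Lemma \ref{alg} and Proposition \ref{lin}. Since $\CD_0\le H\le C\de_1$, the claim follows.
\end{proof}

\begin{lemma}\label{vel}
For a.e.\ $t\in[1,T]$, $\|w\|_{L^\infty(\rho)}\le CH^{1/6}\le C\eps$.
\end{lemma}

\begin{proof}
Assume $H>0$ and let $l\le1$. Condition \eqref{ole} with $\tau=\sqrt l$ gives
$$
w(x_2)-w(x_1)\le C\sqrt l\qquad\text{for a.e. }x_1<x_2\le x_1+l .
$$
Let $\zeta$ be the tent function of height one on an open interval of length $l$. Then $\int\zeta R\ge l/2$ and $|\langle r,\zeta\rangle|\le C(H/l)^{1/2}$. Choose $l$ to be a large multiple of $H^{1/3}$. The interval then has mass at least $l/4$. Since $\int\rho w^2\le2H$, it contains a set of positive mass on which $|w|\le4(H/l)^{1/2}$.

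Apply this to the intervals immediately to the left and to the right of a given point. We get $|w|\le C\sqrt l+4(H/l)^{1/2}\le CH^{1/6}$.
\end{proof}

\subsection{Weighted energy estimates}
For a parameter $L\ge1$ let
\begin{equation}\label{om0}
\om_0(z)=\sech(\be z/2)+e^{\be L}\sech(\be(z-L)).
\end{equation}
Uniformly in $L$, one has $|\om_0'|\le\be\om_0$, $|\om_0^{(k)}|\le C_k\om_0$, and
\begin{equation}\label{om1}
\om_0\ge e^{-\be|z|/2},\qquad \om_0+\int_{-\infty}^z\om_0\le Ce^{\be|z|},\qquad
e^{\be z}\le C\om_0\ \text{ on }[0,L+2].
\end{equation}
Also $\int\om_0\le Ce^{\be L}$.

\begin{proposition}\label{P1}
There is a smooth nondecreasing function $B(z)$, independent of $L$ and with $B'$ compactly supported, for which the following holds. Put $\om=e^B\om_0$, $\vp=\int_{-\infty}^z\om$, and
$$
\CD=\int\om h,\qquad \CK^2=\int e^{-2\be|z|}\psi^2+\langle m,\vp U'\rangle^2 .
$$
Under \eqref{aps} with $\de_1$ small, for a.e.\ $s\in(1,T)$ and all $t\in(s,T]$,
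$$
\int_s^t\CD\le Ce^{\be L}H(s)+C\int_s^t\CK^2 .
$$
\end{proposition}

\begin{proof}
There are four steps.

\medskip
\noindent{\bf Step 1.} {\it The local relative energy inequality.}

\begin{lemma}\label{loc}
Let $I=\CJ-c(N-1)$. Then $h_t+\CF_x\le\CB-\CT$, where
\begin{align*}
\CF&=\tfrac12\rho w^2u+\psi I+\tfrac12U\psi_x^2-UN\Ga,\\
\CB&=U'\big(\tfrac12\psi_x^2-\rho w^2\big)+\big((c-U)N\big)'\,\Ga,\\
\CT&=m\,\CM U+\psi_x\,\CM\Phi'+(n-N)\,\CM\Phi .
\end{align*}
Moreover,
\begin{equation}\label{Ieq}
I-(I_x/n)_x=m+Ur+c\big(\Phi'(e^{-\psi}-1)\big)_x .
\end{equation}
\end{lemma}

\begin{proof}
In view of \eqref{aff}, we only need to multiply \eqref{laws} and \eqref{J} by profiles and apply the Leibniz rule. Introduce the distribution
$$
W=\big(\tfrac12\phi_x^2+n\phi-n+1\big)_t+(\phi\CJ)_x .
$$
Then \eqref{laws} says that $j_t+(\rho u^2)_x=-F$ and $(\frac12\rho u^2)_t+(\frac12\rho u^3)_x\le-W$. Since $U_t+UU_x=-\Phi'+\CM U$, the kinetic part of $h$ satisfies
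$$
(\tfrac12\rho w^2)_t+(\tfrac12\rho w^2u)_x\le-W+UF+m\Phi'-U'\rho w^2-m\,\CM U .
$$
For the field part $g=h-\frac12\rho w^2$ we use $\phi_{xt}=j-\CJ$ and $n_t=-\CJ_x$, and obtain
$$
g_t+(\psi\CJ)_x=W-j\Phi'-\psi_x\Phi_{xt}-(n-N)\Phi_t .
$$
In the sum $W$ cancels:
$$
h_t+\big(\tfrac12\rho w^2u+\psi\CJ\big)_x\le U(F-\rho\Phi')-U'\rho w^2+c\Phi''\psi_x+c(n-N)\Phi'-\CT .
$$
Now insert \eqref{F} and use the identities
\begin{gather*}
RU+c\Phi''=c(N-1),\qquad (n-N)\psi_x=N\Ga_x,\\
c(N-1)\psi_x+c(n-N)\Phi'=\big(c(N-1)\psi\big)_x+cN'\Ga .
\end{gather*}
Moving the total derivatives to the left gives the inequality. Equation \eqref{Ieq} follows from \eqref{J} and the first of these identities.
\end{proof}

\noindent{\bf Step 2.} {\it The nonlocal part of the flux.}

\begin{lemma}\label{flux}
Let $\om_0>0$ be any weight with $|\om_0'|\le\be\om_0$. Let $B$ be smooth and nondecreasing with $B'$ compactly supported, and put $\om=e^B\om_0$. For every $\eta>0$,
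$$
\Big|\int\om\psi I\Big|\le\int\om\Big\{\frac{\rho w^2}{2R}+\frac{\psi^2}{2(1-\be)}\Big\}
+(\eta+C\eps)\int\om h+C_\eta\int\om p\,\psi^2 .
$$
The constants depend on $B$ but not on $\om_0$.
\end{lemma}

\begin{proof}
We have $\om(z')\le e^{\be|z-z'|}e^{B(z')-B(z)}\om(z)$. Moreover $B(z')=B(z)$ unless $|z-z'|\ge|z|-C$. Since $\ka+\be<1$, it follows that
$$
R\,\frac{G\om}{\om}\le\mathsf W:=\frac1{1-\be}+Cp .
$$
Write $I=Gm+I_1$. Young's inequality and the bound $|G(\om\psi)|^2\le G\om\cdot G(\om\psi^2)$ give
$$
\Big|\int\om\psi\,Gm\Big|=\Big|\int m\,G(\om\psi)\Big|
\le\int\om\frac{\rho w^2}{2R}+\frac12\int\om\psi^2\,G(\rho\mathsf W).
$$
Here $G(R\mathsf W)\le(1-\be)^{-1}+Cp$, and $|G(r\mathsf W)|\le C\|r\|_{H^{-1}}\le C\eps$. So the contribution of $Gm$ is bounded as claimed.

By \eqref{Ieq}, the remainder solves
$$
I_1-(I_{1,x}/n)_x=Ur+\big((n^{-1}-1)(Gm)_x+c\Phi'(e^{-\psi}-1)\big)_x .
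$$
By \eqref{rP}, $Ur=U(n-N)+U'\psi_x-(U\psi_x)_x$. The right side therefore has the form $f_0+\pa_xf_1$, with
$$
|f_0|+|f_1|\le C(p+\eps)f,\qquad f=|\psi|+|\psi_x|+|(Gm)_x| .
$$
Since $|(Gm)_x|^2\le G\rho\cdot G(\rho w^2)$, $G\rho\le C$ and $G\om\le C\om$, we have $\int\om f^2\le C\int\om h$.

Let $\zeta$ solve $\zeta-(\zeta_x/n)_x=\om\psi$. Let $\mathsf v$ be either $1/\om_0$ or $p/\om_0$. Then $|\mathsf v'|\le\mathsf v$ and $n\ge1/2$, so multiplication by $\mathsf v\zeta$ gives
$$
\int\mathsf v(\zeta^2+\zeta_x^2)\le C\int\mathsf v\,\om^2\psi^2 .
$$
Consequently
$$
\Big|\int\om\psi I_1\Big|=\Big|\int(f_0\zeta-f_1\zeta_x)\Big|
\le C\Big(\int\om h\Big)^{1/2}\Big(\int\om(p+\eps^2)\psi^2\Big)^{1/2}.
$$
Young's inequality finishes the proof.
\end{proof}

\noindent{\bf Step 3.} {\it Coercivity and the choice of $B$.} Recall that $c-U=c/R$, $N\ge1$ and $UN\Ga\ge0$. By Lemmas \ref{mod} and \ref{vel}, for a.e.\ $t\ge1$,
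$$
\dot Xh-\CF\ge\frac c{2R}\big(\rho w^2+\psi_x^2\big)+\frac c2\psi^2-\psi I-C\eps h .
$$
Since $c_0(1-\be)>1$, there is $\ga>0$, independent of $B$, such that
$$
\frac{c-1}{2R}\rho w^2+\frac c{2R}\psi_x^2+\frac12\Big(c-\frac1{1-\be}\Big)\psi^2\ge5\ga h .
$$
Lemma \ref{flux} with $\eta=\ga/2$ then yields, for $\eps$ small,
\begin{equation}\label{co1}
\int\om(\dot Xh-\CF)\ge4\ga\int\om h-C\int\om p\,\psi^2 .
\end{equation}

Next, $|\CB|\le2|U'|h+Cp\,\psi^2$. We choose $B$ so that
\begin{equation}\label{steep}
2|U'|\vp\le\ga\om .
\end{equation}
Let $\vp_0=\int_{-\infty}^z\om_0$. By \eqref{om1} and \eqref{par},
\begin{equation}\label{adm}
\vp_0\le Ce^{\ka|z|/2}\om_0 .
\end{equation}
For every nondecreasing $B$ we have $\vp/\om\le\vp_0/\om_0$. So \eqref{steep} holds for $|z|\ge l$, where $l$ does not depend on $B$ or $L$.

Now let $B'$ equal a constant $A$ on $[-l-1,l]$. For $|z|\le l$, split the integral defining $\vp(z)$ at $z-1$:
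$$
\frac\vp\om\le e^{-A}\frac{\vp_0}{\om_0}+\frac{e^\be}A .
$$
For large $A$, \eqref{steep} holds everywhere. This fixes $B$, and we obtain
\begin{equation}\label{co2}
\int\om(\dot Xh-\CF)-\int\vp\,\CB\ge3\ga\int\om h-C\int(\om+\vp)p\,\psi^2 .
\end{equation}

\noindent{\bf Step 4.} {\it The modulation terms.} By \eqref{om1} and \eqref{par}, $(\om+\vp)p\le Ce^{-2\be|z|}$ and $\CD_0\le C\CD$. In the part of $\int\vp\CT$ that is proportional to $a$, we integrate the term containing $\psi_x$ by parts. Lemma \ref{mod} then gives
$$
\Big|\int\vp\,\CT\Big|\le C|a|\,\CK+C|\dot c|\,H^{1/2}\le C\CD^{1/2}\CK+C\eps\CD .
$$

For $t\ge1$ the flux $\CF$ has bounded total mass. We may therefore test Lemma \ref{loc} with the bounded function $\vp(x-X(t))$. With \eqref{co2}, this gives
$$
\frac d{dt}\int\vp h+2\ga\CD\le C\CK^2
$$
in the sense of distributions on $(1,T)$. We integrate in time and use $0\le\vp\le Ce^{\be L}$.
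\end{proof}

\subsection{Estimates on the lower order terms}

\begin{proposition}\label{P2}
Under \eqref{aps}, for every $\eta>0$ and all $0\le s<t\le T$,
$$
\int_s^t\CK^2\le C_\eta e^{\be L}H(s)+\big\{\eta+C_\eta(e^{-\be L/2}+\eps^2)\big\}\int_s^t\CD .
$$
\end{proposition}

\begin{proof}
Let $\chi(z)=\chi_0(z-L)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,0]$ and equal to $0$ on $[1,\infty)$. Put
$$
\mu=e^{-\be L/4}+\eps .
$$
Since $2\al=\be/2$, \eqref{om1} gives
\begin{equation}\label{cut}
e^{\al z}\le C\om_0^{1/2}\ \text{ for }z\le L+2,\qquad
e^{\al z}\le Ce^{-\be L/4}\om_0^{1/2}\ \text{ on }[L-1,L+2].
\end{equation}
Hence $\|\chi g\|_{H^k_\al}\le C_k\|\om_0^{1/2}g\|_{H^k}$ for every integer $k$. If $\chi$ is replaced by one of its derivatives, we gain a factor $e^{-\be L/4}$.

We also use that $G_N$ gains two derivatives in these weighted spaces, uniformly in $L$. Indeed, conjugation by either weight turns $N-\pa_z^2$ into $N-(\pa_z-\theta)^2$, where $|\theta|\le\be/2$ and all derivatives of $\theta$ are bounded. This operator is coercive on $H^1$.

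\medskip
\noindent{\bf Step 1.} {\it The equation for $\chi Y$.} By \eqref{rP} and the Cauchy-Schwarz inequality,
\begin{equation}\label{Yw}
\|\om_0^{1/2}r\|_{H^{-1}}+\|\om_0^{1/2}m\|_{H^{-1}}+\|\om_0^{1/2}\psi\|_{H^1}\le C\CD^{1/2}.
\end{equation}
The quantities $\rho w^2$, $\psi_z^2$, $(n-N)\psi_z$ and $N\Ga$ are bounded in absolute value by $Ch$. Finite measures embed in $H^{-1}$, and $\int\om_0^{1/2}h\le CH^{1/2}\CD^{1/2}$. Together with Lemma \ref{mod} and $|c-c_0|\le\de_1$, this shows that
\begin{equation}\label{Rw}
\big\|\om_0^{1/2}\CR\big\|_{H^{-2}\times H^{-2}}+\big\|\om_0^{1/2}(\CA_c-\CA)Y\big\|_{H^{-2}\times H^{-2}}+|\dot c|\le C\eps\CD^{1/2}.
\end{equation}

Let a superscript $0$ denote evaluation at $c=c_0$. By \eqref{Yeq},
$$
\pa_t(\chi Y)=\CA(\chi Y)+aY_1^0+f,
$$
$$
f=(\chi\CA-\CA\chi)Y+\chi(\CA_c-\CA)Y+\chi\CR+a(\chi Y_1-Y_1^0)-\dot c\,\chi Y_2 .
$$
Every local term of the commutator contains $\chi'$. For the nonlocal term, let $q=G_{N^0}r$. Then
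$$
G_{N^0}(\chi r)-\chi q=G_{N^0}(2\chi'q'+\chi''q),\qquad \|\om_0^{1/2}q\|_{H^1}\le C\CD^{1/2}.
$$
By \eqref{cut} and \eqref{Yw}, the commutator is at most $Ce^{-\be L/4}\CD^{1/2}$ in $\CX^{-2}$. Also $\|\chi Y_1-Y_1^0\|_{\CX^{-2}}\le C\mu$ and $|a|\le C\CD^{1/2}$. With \eqref{Rw} we conclude that
\begin{equation}\label{f}
\|f\|_{\CX^{-2}}\le C\mu\,\CD^{1/2}.
\end{equation}

\noindent{\bf Step 2.} {\it Duhamel's formula.} The function $\chi Y$ is bounded with values in $\CX^{-1}$ and Lipschitz with values in $\CX^{-2}$, so Duhamel's formula applies. The projection $\Pi$ removes the term $aY_1^0$. Proposition \ref{lin}, \eqref{f} and Young's inequality for convolutions give
$$
\int_s^t\|\Pi\chi Y\|_{\CX^{-2}}^2\le C\CD(s)+C\mu^2\int_s^t\CD .
$$
The functionals $\ell_i^0$ are bounded on $\CX^{-2}$, and the matrix $(\ell_i^0(Y_k^0))$ is invertible. Therefore
$$
\|\chi Y\|_{\CX^{-2}}\le C\|\Pi\chi Y\|_{\CX^{-2}}+C\sum_{i=1,2}|\ell_i^0(\chi Y)| .
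$$
By \eqref{aps}, $\ell^0_i(\chi Y)=\ell_i^0(\chi Y)-\ell_i(Y)$. This is the pairing of $Y$ with functions that, together with their derivatives, are $O\big((\de_1+\mathbf 1_{z>L})p\big)$. By \eqref{Yw} and \eqref{om1} it is at most $C\mu\CD^{1/2}$. Thus
\begin{equation}\label{weak}
\int_s^t\|\chi Y\|_{\CX^{-2}}^2\le Ce^{\be L}H(s)+C\mu^2\int_s^t\CD .
\end{equation}

\noindent{\bf Step 3.} {\it Bound on $\CK$.} The function $\vp U'$ and its derivatives are $O(e^{-2\be|z|})$. Splitting $m=\chi m+(1-\chi)m$, we get
$$
|\langle m,\vp U'\rangle|\le C\|\chi m\|_{H^{-2}_\al}+Ce^{-\be L}\CD^{1/2}.
$$
By \eqref{rP},
$$
(N-\pa_z^2)(\chi\psi)=\chi r-\chi N\Ga-2\chi'\psi_z-\chi''\psi .
$$
Hence $\|\chi\psi\|_{H^{-1}_\al}\le C\|\chi r\|_{H^{-3}_\al}+C\mu\CD^{1/2}$, while $\|\chi\psi\|_{H^1_\al}\le C\CD^{1/2}$. Finally,
$$
\int e^{-2\be|z|}\psi^2\le\|\chi\psi\|_{H^0_\al}^2+Ce^{-\be L}\CD .
$$
Interpolating between $H^{-1}_\al$ and $H^1_\al$, we obtain
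$$
\CK^2\le(\eta+C_\eta\mu^2)\CD+C_\eta\|\chi Y\|_{\CX^{-2}}^2 .
$$
The proposition now follows from \eqref{weak}.
\end{proof}

\section{Existence of entropy solutions}\label{sec.ex}

\begin{proposition}\label{exist}
Every state $[\rho_0,u_0]$ is the initial value of a global entropy solution.
\end{proposition}

\begin{proof}
We approximate the ions by finitely many sticky charged sheets, together with a frozen background far away.

\medskip
\noindent{\bf Step 1.} {\it Approximate data.} Divide $(-k,k]$ into short half-open intervals. Concentrate the mass and the momentum of each interval at its right endpoint, and discard empty intervals. This gives masses $\mu_i$ at points $x_1<x_2<\cdots$ with velocities $\dot x_i$. Put
$$
\rho^k=\sum_i\mu_i\de_{x_i}+\mathbf 1_{|x|>k},\qquad j^k=\sum_i\mu_i\dot x_i\de_{x_i}.
$$
The restriction of $\rho_0-1$ to the complement of $(-k,k]$ equals
$$
(n_0-1)\mathbf 1_{|x|>k}-(\phi_0'\mathbf 1_{|x|>k})'
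$$
plus two Dirac masses of size $|\phi_0'(\pm k+)|$. By Lemma \ref{poisson} it tends to zero in $H^{-1}$. For fine enough partitions we therefore have $\rho^k(0)-\rho_0\to0$ in $H^{-1}$ and $j^k(0)\to j_0$ in distributions. Lemma \ref{poisson} and Jensen's inequality give $\limsup\CE^k(0)\le\CE(0)$.

\medskip
\noindent{\bf Step 2.} {\it Dynamics.} We drop the index $k$ from the fields. The sheets move according to $\ddot x_i=-\{\phi_x\}_i$, where $\{\phi_x\}_i$ is the mean of the two limits of $\phi_x$ at $x_i$. Sheets that meet merge, with conservation of mass and momentum. We have
$$
\phi=G(\rho^k-1)-G(n-1-\phi),
$$
and $\phi\in H^1$ depends continuously on the positions. So the accelerations are bounded and extend continuously to the closure of the set of ordered positions. There are only finitely many mergers, and Peano's theorem gives a global motion.

The continuity equation holds, so Lemma \ref{current} applies. Between the trajectories, $\phi_{xx}=n-\mathbf 1_{|x|>k}$ and $\phi_{xt}=-\CJ$ are bounded. Across the $i$-th trajectory $\phi_x$ jumps by $-\mu_i$. Hence
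\begin{align*}
\big(n-\tfrac12\phi_x^2\big)_x&=\phi_x\mathbf 1_{|x|>k}+\sum_i\mu_i\{\phi_x\}_i\de_{x_i},\\
\big(\tfrac12\phi_x^2+n\phi-n\big)_t+(\phi\CJ)_x&=\sum_i\mu_i\dot x_i\{\phi_x\}_i\de_{x_i}.
\end{align*}
A merger can only lower the kinetic energy. Thus the momentum equation in \eqref{laws} holds for $|x|<k$, the energy inequality holds on all of $\R$, and $\CE^k$ is nonincreasing. Integrating $(\phi_x^3)_x$ over $\R$ also gives
\begin{equation}\label{acc}
\sum_i\mu_i\{\phi_x\}_i^2\le\int n\phi_x^2\le C .
\end{equation}

Consider a sheet present at time $t$. At earlier times, the centre of mass of its constituents is a $C^{1,1}$ curve with acceleration at most $\Lambda(\CE^k(0))$. The curves of two different sheets are ordered. Taylor's formula on $[t-\tau,t]$ gives \eqref{ole} for the sheets, with the constant $\Lambda(\CE^k(0))$. As in the Introduction, the velocities are then bounded on compact subsets of $(0,\infty)\times\R$, uniformly for large $k$.

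\medskip
\noindent{\bf Step 3.} {\it Compactness.} By Lemmas \ref{poisson} and \ref{current}, $\phi^k$ is bounded in $L^\infty_tH^1$ and uniformly Lipschitz in $t$ with values in $L^2$. Moreover $\phi^k_x$ is bounded in $L^\infty_tBV_{\rm loc}$. Along a subsequence, $\phi^k$ converges locally uniformly, $\phi^k_x(t)$ converges in $L^2_{\rm loc}$ for every $t$, and $\CJ^k$ converges weakly. By the conservation laws, $[\rho^k,j^k](t)$ converges in distributions, locally uniformly in $t$. Lower semicontinuity shows that the limit is a state for every $t$, with $\CE(t)\le\CE(0)$.

It remains to identify the limits of the nonlinear kinetic terms. Label the moving ions by their mass $y$, counted from $x=0$ at time zero. Let $\xi^k(t,y)$ be their position, $v^k=\pa_t\xi^k$ their velocity and $b^k$ the acceleration of the sheet that carries them. The range of labels exhausts $\R$. The functions $v^k(t)$ and $b^k(t)$ are bounded in $L^2_y$, by the energy bound and \eqref{acc}. Since $\xi^k$ is nondecreasing in $y$,
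$$
\xi^k(0,y-1)-Ct\le\xi^k(t,y)\le\xi^k(0,y+1)+Ct
$$
whenever these labels are in the range. Thus bounded sets of labels correspond to bounded sets of positions, and conversely. By Helly's theorem, a subsequence of $\xi^k$ converges to some $\xi$ in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$.

By stickiness, $v^k(s+\tau)$ is the orthogonal projection of $v^k(s)+\int_s^{s+\tau}b^k$ onto the functions that are constant on each sheet at time $s+\tau$. For $\tau\le1$, Pythagoras' theorem gives
$$
\|v^k(s+\tau)-v^k(s)\|_{L^2}^2\le2\|v^k(s)\|_{L^2}^2-2\|v^k(s+\tau)\|_{L^2}^2+C\tau .
$$
The integral of the right side over $s\in(0,T)$ is at most $C_T\tau$. So $v^k$ lies within $C_T\sqrt\tau$ of $(\xi^k(\cdot+\tau)-\xi^k)/\tau$ in $L^2_{t,y}$, uniformly in $k$. It follows that $v^k\to v=\pa_t\xi$ strongly in $L^2_{\rm loc}$.

For a.e.\ pair of labels, $v(t,y_1)=v(t,y_2)$ for a.e.\ $t$ at which $\xi(t,y_1)=\xi(t,y_2)$. Since $\xi$ is monotone in $y$, this means that $v(t,y)=u(t,\xi(t,y))$ for a.e.\ $t$, where $u=j/\rho$. With the local bound on the velocities, we conclude that $\rho^k(u^k)^l\to\rho u^l$ for $l=2,3$ on $\{t>0\}$. Hence \eqref{laws} passes to the limit. So does \eqref{ole}, by convergence almost everywhere in the labels.
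\end{proof}

\section{Global stability and large time behavior}\label{sec.gl}

\begin{proof}[Proof of Theorem \ref{main}]
Existence is Proposition \ref{exist}. Let $[\rho,u]$ be any entropy solution with the given data.

\medskip
\noindent{\bf Step 1.} {\it Modulation.} The map $(t,c,X)\mapsto(\ell_1(Y),\ell_2(Y))$ is smooth in $(c,X)$. By \eqref{laws}, it is Lipschitz in $t$ together with its derivatives in $(c,X)$. Its Jacobian in $(c,X)$ is
$$
\begin{pmatrix}-\ell_1(Y_2)&0\\0&\ell_2(Y_1)\end{pmatrix}+O(H^{1/2}).
$$
This matrix is invertible when $H$ is small and $c$ is near $c_0$. The implicit function theorem gives parameters at $t=0$ that satisfy the two orthogonality conditions, with
$$
|c(0)-c_0|+|X(0)|\le C\de,\qquad H(0)\le C\de^2 .
$$
By \eqref{Hc}, $H$ stays small as long as $|c-c_0|\le\de_1$. So the parameters continue as Lipschitz functions as long as this bound holds. Let $[0,T]$ be any interval on which it does.

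\medskip
\noindent{\bf Step 2.} {\it Orbital stability.} By Lemma \ref{mod} and \eqref{Hc},
$$
|\dot c|\le CH\le C\de^2+C|c-c(0)| .
$$
Gronwall's inequality gives $H\le C\de^2$ for $t\le\min\{T,2\}$.

If $T>2$, we insert Proposition \ref{P2} into Proposition \ref{P1}, with some admissible $s\in(1,2)$. We first choose $\eta$ small, then $L$ large, and then $\de_1$ small, so that the term $\int\CD$ on the right is absorbed. From now on these parameters are fixed, and constants may depend on them. In all cases
\begin{equation}\label{fin}
\int_0^T\CD\le C\de^2 .
\end{equation}
Lemma \ref{mod} now gives $\int_0^T|\dot c|\le C\de^2$. Hence $H\le C\de^2$ by \eqref{Hc}, and $|c-c_0|\le C\de$. If $\de_0$ is small, the last bound is less than $\de_1/2$, so the parameters are global. This proves \eqref{orb}, and the bound on $w$ is Lemma \ref{vel}.

\medskip
\noindent{\bf Step 3.} {\it Large time behavior.} Since $\dot c\in L^1(0,\infty)$ and $a\in L^2(0,\infty)$, the first two limits in \eqref{asy} exist and agree.

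Let $\om_*(x)=\sech(\be x)$ and $\vp_*=\int_{-\infty}^x\om_*$. Let $y(t)$ be Lipschitz with $\dot y\ge\si'$. We apply Lemma \ref{flux} with $B=0$ and the weight $\om_*(x-y(t))$. For $t\ge1$ we have $|\CF-\psi I|\le C(p+\eps)h$, and $\si'>(1-\be)^{-1}$. So, if $\de_1$ was chosen small enough,
$$
\int\om_*(x-y)(\dot yh-\CF)\ge-C\CD_0 .
$$
By Lemma \ref{mod}, $\int(|\CB|+|\CT|)\le C\CD_0$. Lemma \ref{loc} then gives, for a.e.\ $s>1$ and a.e.\ $t>s$,
\begin{equation}\label{mono}
\int\vp_*(x-y(t))\,h(t)\le\int\vp_*(x-y(s))\,h(s)+C\int_s^\infty\CD_0 .
\end{equation}
The left side is lower semicontinuous in $t$, so \eqref{mono} holds for every $t>s$.

Let $\eta>0$. Choose an admissible $s$ with $\int_s^\infty\CD_0\le\eta$. Then choose $l$ with $\int\vp_*(z-l)h(s)\le\eta$. Since $\dot X\ge\si'$, \eqref{mono} with $y=X+l$ gives
$$
\int\vp_*(z-l)\,h(t)\le C\eta\qquad\text{for all }t\ge s .
$$
By \eqref{om1}, $\vp_*(z)\le2\vp_*(z-l)+C_l\,\om(z)$. By \eqref{fin}, there is an admissible time $s'>s$ with $C_l\CD(s')\le\eta$. Hence $\int\vp_*(z)h(s')\le C\eta$.

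We apply \eqref{mono} once more, starting at $s'$, with $y(t)=X(s')+\si'(t-s')$. This gives $\int_{x>y(t)}h(t)\le C\eta$ for all $t\ge s'$. Since $y(t)<\si t$ for large $t$ and $\eta$ is arbitrary, \eqref{asy} follows.
\end{proof}

\section{Appendix}

We first record two facts about the Poisson equation.

\begin{lemma}\label{poisson}
If $\rho-1\in H^{-1}$, the equation $-\phi_{xx}=\rho-e^\phi$ has a unique solution $\phi\in H^1$. The solution map is Lipschitz on bounded sets. For a state, $\phi_x\in BV_{\rm loc}$ tends to zero at infinity. Moreover $\|\phi\|_{H^1}+\|\phi_x\|_{L^\infty}\le\Lambda(\CE)$ for a continuous nondecreasing function $\Lambda$, and $\|j\|_{H^{-1}}$ is bounded in terms of $\CE$.
\end{lemma}

\begin{proof}
Let $K=\int\big(\phi_x^2+\min\{\phi^2,|\phi|\}\big)$. Since $\int|\phi_x|\min\{|\phi|,|\phi|^{1/2}\}\le K$, we have $\|\phi\|_{L^\infty}\le C(1+K^{2/3})$. Hence $\|\phi\|_{H^1}\le C(1+K^{5/6})$. The strictly convex functional
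$$
\int\big(\tfrac12\phi_x^2+e^\phi-1-\phi\big)-\langle\rho-1,\phi\rangle
$$
is therefore coercive on $H^1$. Its minimizer is the solution, and it is bounded when $\rho-1$ is bounded in $H^{-1}$. Testing the difference of two equations with the difference of their solutions gives the Lipschitz bound.

Next, $\min\{\phi^2,1\}\le C(n\phi-n+1)$, so $\int|\phi_x|\min\{|\phi|,1\}\le C\CE$. This bounds $\|\phi\|_{L^\infty}$, and then $\|\phi\|_{H^1}$, in terms of $\CE$. Since $\rho\ge0$, we have $\phi_{xx}\le n$. Thus $\phi_x$ is locally of bounded variation, and $|\phi_x(x)|^3\le3\|n\|_{L^\infty}\|\phi_x\|_{L^2(J_x)}^2$ on an interval $J_x$ of bounded length next to $x$. This gives the bound on $\phi_x$ and its decay. Finally, $\int\theta^2\,d\rho\le C\|\theta\|_{H^1}^2$, and the Cauchy-Schwarz inequality gives the bound on $j$.
\end{proof}

\begin{lemma}\label{current}
Let a weakly continuous family of states of bounded energy satisfy $\rho_t+j_x=0$. Then $\phi$ is Lipschitz in $t$ with values in $L^2$. The current $\CJ=j-\phi_{xt}$ is bounded in $L^\infty_tH^1$ in terms of the energy, and \eqref{J} holds.
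\end{lemma}

\begin{proof}
The difference $d=\phi(t)-\phi(s)$ solves $-d_{xx}+Vd=-\pa_x\int_s^tj$, with $C^{-1}\le V\le C$. Let $-\theta_{xx}+V\theta=d$. Then $\|\theta\|_{H^2}\le C\|d\|_{L^2}$, and
$$
\|d\|_{L^2}^2=\Big\langle\int_s^tj,\theta_x\Big\rangle\le C|t-s|\,\|d\|_{L^2}.
$$
So $\phi_t\in L^\infty_tL^2$ and $\CJ\in L^\infty_tH^{-1}$. The Poisson equation gives $\CJ_x=-n_t=-n\phi_t\in L^\infty_tL^2$. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Here $c=c_0$. The operator $\CA$ is the sum of $(c-U)\pa_z$ and an operator that is bounded on every $\CX^s$. Since $c-U$ is bounded below, $\CA$ generates a group on every $\CX^s$, with domain $\CX^{s+1}$.

\medskip
\noindent{\bf Step 1.} {\it Independence of the weight.} Let $\operatorname{Re}\la\ge0$. The equation $\CA Y=\la Y$ is a first order system for $[r,m,G_Nr,(G_Nr)']$, whose coefficients converge exponentially as $z\to\pm\infty$. The exponents $\nu$ of the limiting system satisfy
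$$
\la=c\nu\pm\frac{\nu}{\sqrt{1-\nu^2}} .
$$
Suppose that $\operatorname{Re}\nu=-\theta$ with $0<\theta<2\ka$. We have
$$
\frac{\nu}{\sqrt{1-\nu^2}}=\frac2\pi\int_0^\infty\frac{\nu\,ds}{1+s^2-\nu^2},\qquad
\Big|\operatorname{Re}\frac{\nu}{1+s^2-\nu^2}\Big|\le\frac{\theta}{1+s^2-\theta^2}.
$$
Hence $\operatorname{Re}\la\le-c\theta+\theta(1-\theta^2)^{-1/2}<0$, which is a contradiction.

So there are no exponents in the strip $-2\ka<\operatorname{Re}\nu<0$. By the asymptotic theory of linear ordinary differential equations, the eigenfunctions and Jordan chains for $\la$ are the same in all $\CX^0_\theta$ with $0<\theta<2\ka$. In particular $(\CS)$ holds for the value of $\al$ in \eqref{par}.

\medskip
\noindent{\bf Step 2.} {\it The linear energy estimate.} Let $Y$ be a real solution of the linearized system with data in $C_c^\infty$. Put $w=m/R$, $\psi=G_Nr$ and $h=\frac12(Rw^2+\psi_x^2+N\psi^2)$. In the variables $(t,x)$,
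$$
r_t+(m+Ur)_x=0,\qquad w_t+(Uw)_x=-\psi_x .
$$
Let $I=m+Ur-\psi_{xt}$. Then $I_x=-(N\psi)_t$, and therefore
$$
I-(I_x/N)_x=m+Ur-c(\Phi'\psi)_x .
$$
Moreover,
\begin{align*}
(\tfrac12Rw^2)_t+(\tfrac12RUw^2)_x&=-U'Rw^2-m\psi_x,\\
\tfrac12(\psi_x^2+N\psi^2)_t+(\psi I)_x&=(m+Ur)\psi_x+\tfrac c2N'\psi^2 .
\end{align*}
Adding, and using $r=N\psi-\psi_{xx}$, we find $h_t+\CF_x=\CB$. Here $\CF$ and $\CB$ are as in Lemma \ref{loc}, with $[\rho,u,\Ga]$ replaced by $[R,U,\frac12\psi^2]$.

The proofs of Lemma \ref{flux} and of \eqref{co2} now apply with $\rho=R$, $n=N$, $\dot X=c$ and $\eps=0$. The only properties of the weight used there are $|\om_0'|\le\be\om_0$ and \eqref{adm}. So we may take $\om_0=e^{2\al z}$. Then $\vp$ and $\om$ are both comparable to $e^{2\al z}$, and $\|Y\|_*^2=\int\vp h$ defines an equivalent Hilbert norm on $\CX^0$. We obtain $\ga'>0$ such that
$$
\|e^{\CA}Y\|_*^2\le e^{-\ga'}\|Y\|_*^2+C\int_0^1\big\|p^{1/2}G_Nr(t)\big\|_{H^0_\al}^2\,dt .
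$$
By density and complexification this holds on all of $\CX^0$.

\medskip
\noindent{\bf Step 3.} {\it Decay.} The map $Y\mapsto p^{1/2}G_Nr$ is compact from $\CX^0$ to $H^0_\al$. If $Y^k\rightharpoonup0$, the last integral therefore tends to zero, by dominated convergence. Hence the essential norm of $e^{\CA}$ is less than one, that is, the semigroup is quasi-compact.

For such a semigroup, the spectrum of the generator in $\{\operatorname{Re}\la\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. By $(\CS)$, this proves the decay estimate on $\CX^0$. For large $\la$, the operator $(\la-\CA)^2$ is an isomorphism from $\CX^0$ onto $\CX^{-2}$. It commutes with the group and preserves $\operatorname{span}\{Y_1,Y_2\}$. It therefore carries the projection and the estimate to $\CX^{-2}$.

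Finally, $\CA$ is invertible on the range of $\Pi$. By Lemma \ref{alg}, $\ell_1$ vanishes on this range and on $Y_1$. Since $\ell_1$ is not the zero functional, $\ell_1(Y_2)\ne0$.
\end{proof}

\end{document}
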